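\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\trop}{\operatorname{trop}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sect}[1]{\par\bigskip\noindent\textbf{#1}\ }
\newcommand{\itm}[1]{\par\medskip\noindent\textbf{#1}\ }

\title{Non-archimedean SYZ fibrations over general valued fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\sect{1 Introduction.}
The purpose of this note is to construct the non-archimedean SYZ fibration of a Calabi--Yau variety without assuming that the ground field is discretely valued. Kontsevich and Soibelman [KS] proposed that the Berkovich space of a maximally degenerate Calabi--Yau variety retracts onto a canonical skeleton, and that the retraction is a torus fibration outside codimension two. This was proved in [NX] and [NXY] over $k((t))$, for $k$ of characteristic zero. I will prove it for all fields of residue characteristic zero. These include the Novikov field, the natural ground field of mirror symmetry. I will also prove it in mixed and positive characteristic, in every dimension, once the residue characteristic is large in terms of the Hilbert polynomial.

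A \emph{non-archimedean field} $K$ is a field complete for a nontrivial non-archimedean absolute value. Its ring of integers is $K^\circ$. A \emph{Calabi--Yau variety} is a smooth, projective, geometrically connected variety with trivial canonical bundle. Its dimension is always $n$.

\itm{1.1 Definition.}
Let $X$ be a Calabi--Yau variety over $K$, and $\Omega$ a volume form on $X$. If $K$ is algebraically closed, the \emph{essential skeleton} $\Sk(X)\subset X^{\an}$ is the locus where Temkin's K\"ahler seminorm $\|\Omega\|$ is maximal (see 2.5). In general, $\Sk(X)$ is the image of the essential skeleton over the completed algebraic closure of $K$.

\medskip
For discretely valued fields of residue characteristic zero, this is the skeleton of [KS] and [MN], by [Te, \S 8].

\itm{1.2 Definition.}
Let $\trop:(\Gm^n)^{\an}\to\R^n$ be the map $(-\log|z_1|,\dots,-\log|z_n|)$. A continuous map $\rho:X^{\an}\to P$ is an \emph{affinoid torus fibration} at $p\in P$ if, over a neighborhood of $p$, it is isomorphic to $\trop^{-1}(V)\to V$ for an open set $V\subset\R^n$. The isomorphism is to be analytic on the source and a homeomorphism on the target.

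\medskip
These are the results.

\itm{1.3 Theorem.}
\emph{Let $X$ be a Calabi--Yau variety over a non-archimedean field $K$ of residue characteristic zero. Then $\Sk(X)$ is a compact polyhedron and a strong deformation retract of $X^{\an}$.}

\itm{1.4 Theorem.}
\emph{Assume moreover that $\dim\Sk(X)=n$. After a finite extension of $K$, there are a finite polyhedral decomposition of $\Sk(X)$ and a retraction $\rho:X^{\an}\to\Sk(X)$ which is an affinoid torus fibration outside the cells of dimension $\le n-2$. The map $\rho$ is homotopic to the identity relative to $\Sk(X)$.}

\medskip
Both are special cases of the next statement, because $X$ comes from a family over a finitely generated subring of $K$.

\itm{1.5 Theorem.}
\emph{Let $B$ be a scheme of finite type over $\Z$, and $\cX\to B$ a smooth projective family of Calabi--Yau varieties. There is an integer $\nu\ge1$ with the following property. Let $K$ be a non-archimedean field with $|\nu|=1$, and let $b\in B(K)$. Then the conclusions of 1.3 and 1.4 hold for $X=\cX_b$. Moreover $\Sk(X)$ is homeomorphic to $\Sk(\cX_{b_0})$ for some point $b_0$ of $B$ with values in a discretely valued field of residue characteristic zero.}

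\medskip
The point $b$ need not be integral, and there is no condition on the ramification of $K$. Taking for $B$ the Calabi--Yau locus in a Hilbert scheme, we see that $\nu$ can be chosen to depend only on the Hilbert polynomial and the ambient projective space. For instance, for all but finitely many $p$, every maximally degenerate smooth quintic 3-fold over $\C_p$ has an SYZ fibration over the 3-sphere (see 4.2).

\itm{1.6}
The proofs in [NX], [KNX] and [NXY] run the minimal model program over an algebraic curve, and reach $k((t))$ by approximation. This does not apply to a variety whose equations have coefficients with rationally independent valuations, since no discretely valued subfield contains an approximation to such coefficients. Over general fields, abelian varieties were treated by uniformization in [Be1, \S 6.5], and Temkin [Te] proved that $\Sk(X)$ is piecewise linear in residue characteristic zero. I know of no earlier general result over such fields on its homotopy type or on the fibration.

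\itm{1.7}
We do all the birational geometry in characteristic zero, over a base of higher dimension, and only afterwards pull back to $K^\circ$. Several parts of this plan come from elsewhere. Semistable reduction over such a base is due to [AK], [ATW] and [ALT]. Polystable models over valuation rings are constructed in [ALPT]. Karu [Ka] combined weak semistable reduction with the minimal model program. Denef [De] used toroidal models to pass between characteristic zero and large residue characteristic.

Two things remain to be done. For 1.3, we reproduce the skeleton, with its Galois action, over a discretely valued field, where [NX] applies. For 1.4, we define $\rho$ by the formula of [NXY], and replace their analysis of formal neighborhoods by a gluing argument that works over any field.

\itm{1.8 Remark.}
The integer $\nu$ is not explicit. The method says nothing about the primes dividing $\nu$, or about analytic spaces that are not algebraic.

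\medskip
Skeleta of semistable families are recalled in \S 2, and the models are built in \S 3. The part of 1.5 that corresponds to 1.3 is proved in \S 4, and the part that corresponds to 1.4 in \S 5.

\sect{2 Semistable families and their skeleta.}
In this section $\Lambda$ is a field or a ring $\Z[1/\nu]$.

\itm{2.1 Definition.}
Let $S$ be a smooth scheme or Deligne--Mumford stack over $\Lambda$, with a relative simple normal crossing divisor $\Delta=\sum\Delta_i$. A projective morphism $f:Y\to S$ with geometrically connected fibers of dimension $n$ is \emph{semistable} if:

2.1.1 $Y$ is smooth over $\Lambda$, and $D=f^*\Delta$ is a relative simple normal crossing divisor.

2.1.2 \'Etale locally there are coordinates $t_1,\dots,t_d$ on $S$, with $\Delta=(t_1\cdots t_r=0)$, and coordinates on $Y$, such that $t_1,\dots,t_r$ are products of disjoint sets of coordinates and $t_{r+1},\dots,t_d$ are further coordinates.

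We also say that a morphism is semistable at a point of its source if these conditions hold near that point.

\itm{2.2}
Let $s$ be a geometric point of $S$, and $I=\{i: s\in\Delta_i\}$. Consider sets $J=\coprod_{i\in I}J_i$, where $J_i$ is a nonempty set of components of $f^*\Delta_i$. Let $D_J$ be the intersection of the members of $J$, with $D_\emptyset=Y$. A \emph{stratum} of $Y_s$ with label $J$ is a connected component $W$ of $D_J\cap Y_s$. It is smooth of dimension $n-|J|+|I|$. We attach to it the product of simplices
\[
\sigma_W=\Bigl\{\beta\in\R_{\ge0}^J:\ \sum_{E\in J_i}\beta_E=1\text{ for all }i\in I\Bigr\},
\]
of dimension $n-\dim W$. Its relative interior is denoted $\sigma_W^\circ$. If $W\subset W'$, then $\sigma_{W'}$ is a face of $\sigma_W$. Gluing along faces gives a finite complex $\Sigma_s$.

Let $T$ be the connected component of $\bigcap_{i\in I}\Delta_i\setminus\bigcup_{i\notin I}\Delta_i$ that contains $s$. Each $D_J$ is smooth and proper over $T$, so its Stein factorization is a finite \'etale cover of $T$. The face relations are maps between these covers. Hence \emph{the complexes $\Sigma_s$, with their labels, form a local system on $T$}.

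\itm{2.3}
Let $K$ be a non-archimedean field, and $\gamma:\Spec K^\circ\to S$ a morphism whose generic point does not map to $\Delta$. Let $s$ be a geometric point over its closed point, $Y_\gamma$ the pull-back of $Y$, and $X$ the generic fiber of $Y_\gamma$. We call $\gamma$ \emph{split} if all strata of $Y_s$ are defined over the residue field of $K$.

For $i\in I$, an equation of $\Delta_i$ gives an element $t_i\in K^\circ$ with $w_i=-\log|t_i|\in(0,\infty)$. Locally, $Y_\gamma$ is \'etale over $\mathbb T_J\times\Gm^l$, where
\[
\mathbb T_J=\Spec K^\circ[x_E:E\in J]\Big/\Bigl(\prod_{E\in J_i}x_E-t_i:\ i\in I\Bigr).
\]
The generic fiber of $\mathbb T_J\times\Gm^l$ is a torus $\Gm^n$. A \emph{Gauss point} of this torus is a point of the form $|\sum c_mz^m|=\max|c_m|r^m$, with $r\in\R_{>0}^n$.

The formal completion of $Y_\gamma$ is nondegenerate and polystable, so the following applies to it. We write $\red$ for the reduction map from $X^{\an}$ to the special fiber of a proper model.

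\itm{2.4 Theorem} [Be2, 5.2, 5.4, 8.1].
\emph{Let $\gamma$ be split. There is an embedding $\Sigma_s\subset X^{\an}$ whose image, in every chart as in 2.3, is the preimage of the set of Gauss points. A point $\beta\in\sigma_W^\circ$ reduces to the generic point of $W$, and satisfies $-\log|x_E|=w_i\beta_E$ for $E\in J_i$. There is a strong deformation retraction of $X^{\an}$ onto $\Sigma_s$. The embedding and the deformation are compatible with extensions of $K$, and with automorphisms of $Y_\gamma$ lying over isometric automorphisms of $K$.}\qed

\itm{2.5}
We need only the following about the K\"ahler seminorm [Te, \S\S 5--6]. At a point $x$ it is computed on the completed residue field $\mathcal H(x)$. On 1-forms it is the largest seminorm with $\|dh\|\le|h|$ for all $h$. On $n$-forms it is the largest seminorm with $\|\eta_1\wedge\dots\wedge\eta_n\|\le\prod\|\eta_j\|$.

\itm{2.6 Lemma.}
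\emph{Assume that $K_{Y/S}\sim N+f^*L$, where $N=\sum a_EE$ is effective and supported on $D$. Let $\Sigma^0_s\subset\Sigma_s$ be the subcomplex of cells whose label contains no component of $N$. If $\gamma$ is split and $\Sigma^0_s\neq\emptyset$, then $\Sk(X)=\Sigma_s^0$.}

\begin{proof}
By 2.4 we may assume that $K$ is algebraically closed. Work in a chart, with torus coordinates $z_1,\dots,z_n$, and put $\eta=\dlog z_1\wedge\dots\wedge\dlog z_n$. This form generates the relative canonical bundle. Let $x$ be a point that reduces into the chart. By 2.5, $\|\eta\|_x\le1$. I claim that equality holds exactly when $x\in\Sigma_s$.

Suppose that $z(x)$ is a Gauss point. The derivations $z_j\,\partial/\partial z_j$ do not increase absolute values on $\mathcal H(z(x))$. The chart is \'etale over $K^\circ$, so $\mathcal H(x)$ is unramified over $\mathcal H(z(x))$, and the same is true on $\mathcal H(x)$. Contraction with the wedge product of these derivations therefore has norm $\le1$. It sends $\eta$ to $1$, so $\|\eta\|_x=1$.

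Suppose that $z(x)$ is not a Gauss point. The group $|K^\times|$ is divisible. So after a monomial change of coordinates and a rescaling, we may assume that $|z_1|=\dots=|z_q|=1$ at $x$, and that the other $|z_j|$ are multiplicatively independent modulo $|K^\times|$. The residues of $z_1,\dots,z_q$ are then algebraically dependent over the residue field of $K$. Choose a relation of least degree, and lift it to $P\in K^\circ[z_1,\dots,z_q]$. The relation has a nonzero partial derivative, say in $z_1$, because the residue field is perfect. Thus $|P|<1$ and $|z_1\,\partial P/\partial z_1|=1$ at $x$. Since
\[
\eta=(z_1\,\partial P/\partial z_1)^{-1}\,dP\wedge\dlog z_2\wedge\dots\wedge\dlog z_n,
\]
we get $\|\eta\|_x<1$. This proves the claim.

There is a volume form $\Omega$ on $X$ which in every chart is a unit times $\prod x_E^{a_E}\eta$. Hence $\|\Omega\|\le1$, with equality exactly at the points of $\Sigma_s$ where $|x_E|=1$ for all $E\subset N$. These are the points of $\Sigma^0_s$.
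\end{proof}

\sect{3 The two models.}
We begin the proof of 1.5. By Noetherian induction we may assume that $B$ is integral, and it is enough to treat the points of some dense open subset $B^\circ$. If the function field of $B$ has characteristic $p$, take $\nu=p$, and there are no points to consider. So we assume that it has characteristic zero.

The first model comes from the following theorem, applied to a projective compactification of $\cX_\Q\to B_\Q$.

\itm{3.1 Theorem} ([ALT, \S 4], using [ATW]).
\emph{There are a smooth, proper, connected Deligne--Mumford stack $\cS$ over $\Q$, a simple normal crossing divisor $\Delta\subset\cS$, and a semistable morphism $f:\cY\to\cS$, such that a dense open subset of $B_\Q$ is an open substack of $\cS\setminus\Delta$, and $f$ is the given family over it.}\qed

\medskip
The components of $\Delta$ and $D$ are smooth, as 2.1 requires, because the construction in [ALT] passes through barycentric subdivisions. We use a stack rather than an alteration in order to keep track of Galois actions.

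\itm{3.2}
The generic fiber of $f$ has trivial canonical bundle, so $K_{\cY/\cS}$ is linearly equivalent to a vertical divisor. Every vertical prime divisor dominates a prime divisor $P\subset\cS$. The divisor $f^*P$ is reduced, and it is irreducible if $P\not\subset\Delta$. Subtracting pull-backs, we obtain
\[
K_{\cY/\cS}\sim N+f^*L,
\]
where $N$ is effective, is supported on $D$, and omits at least one component of each $f^*\Delta_i$.

The second model is obtained by contracting $N$. It is only needed on \'etale charts of $\cS$.

\itm{3.3 Proposition.}
\emph{Let $S$ be an affine variety over $\overline\Q$, \'etale over $\cS_{\overline\Q}$. Let $f:Y\to S$ be the pull-back of $\cY$, and put $Y^0=Y\setminus\Supp N$. There is a projective morphism $g:Z\to S$, with $Z$ normal and $\Q$-factorial, such that $Y^0$ is an open subset of $Z$ with complement of codimension $\geq2$, and $K_{Z/S}\sim g^*L$. Define the strata of a geometric fiber $Z_s$ as in 2.2, using the components of $g^*\Delta$. Then:}

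3.3.1 \emph{Every stratum of $Z_s$ is irreducible and meets $Y^0$.}

3.3.2 \emph{All minimal strata of $Z_s$ have the same dimension.}

3.3.3 \emph{The morphism $g$ is semistable along every stratum of dimension $\le1$.}

\begin{proof}
By 3.2, $N$ is very exceptional over $S$: it is vertical, and every prime divisor of $S$ is dominated by a prime divisor not in $N$. By [Bi, 1.8], a minimal model program for $K_Y$ over $S$, with scaling of an ample divisor, then terminates with a model $Z$ on which $N$ has been contracted. Every step contracts only curves on which $N$ is negative, so it is an isomorphism on $Y^0$. This gives the first assertions. Note that $Z$ is terminal and $K_Z$ is Cartier.

The three remaining conditions are constructible in $s$ [EGA, \S 9], so we may assume that $s$ is a closed point. Add general hypersurfaces through $s$ to $\Delta$, to get a simple normal crossing divisor $\Delta'$ with $\dim S$ components through $s$. By 2.1.2, $f^*\Delta'$ has simple normal crossings.

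Since $f^*\Delta'$ is a pull-back, our program is also a minimal model program for $K_Y+f^*\Delta'$. Over a curve, this is the reason why semistable singularities are preserved by the program [Co, \S 2]. Here we use it for all $\Delta'$ at once. It shows that $(Z,D')$ is divisorial log terminal, where $D'=g^*\Delta'$. By [Ko, 4.16], the connected components of intersections of components of $D'$ are irreducible and normal, and they are exactly the log canonical centers. Those contained in $Z_s$ are the strata of $Z_s$.

The pairs $(Y,f^*\Delta'-N)$ and $(Z,D')$ are crepant. So the log discrepancies of a divisorial valuation $v$ satisfy
\[
A_{Z,D'}(v)=A_{Y,f^*\Delta'}(v)+v(N).
\]
Both terms on the right are nonnegative. If the left side vanishes, then $v(N)=0$, and the center of $v$ meets $Y^0$. This proves 3.3.1.

The divisor $K_Z+D'$ is trivial over $S$, and $Z_s$ is connected. By [Ko, 4.40], the minimal log canonical centers over $s$ are $\mathbb P^1$-linked, and so have the same dimension. This is 3.3.2.

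For 3.3.3 it is enough to show that $Z$ is smooth, and $D'$ has simple normal crossings, along such a stratum. Over a discrete valuation ring this is proved in [NXY, \S 4]. At a stratum of dimension $0$ it holds because $(Z,D')$ is divisorial log terminal. So let $z$ be a point of a 1-dimensional stratum $C$, and assume that $z$ is not itself a stratum. If $e=\dim Z$, exactly $e-1$ components of $D'$ pass through $z$. We work \'etale locally at $z$.

These components generate a finite subgroup of the local class group. Let $\pi:(\tilde Z,\tilde z)\to(Z,z)$ be the associated abelian cover, with group $A$. It is \'etale over the smooth locus of $Z$, and the pull-back of each component is Cartier. The log canonical centers of $(\tilde Z,\pi^*D')$ are the components of the preimages of those of $(Z,D')$. In particular $\tilde z$ is not one of them. An intersection of centers is a union of centers, and a minimal center is normal. So $\tilde C=\pi^{-1}(C)$ is a smooth curve.

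Now $\tilde Z$ is log terminal, hence Cohen--Macaulay. The intersection of the $e-1$ Cartier divisors is generically reduced, hence reduced, and so it is equal to $\tilde C$. Therefore $\tilde Z$ is smooth. It has coordinates $x_1,\dots,x_e$ which are eigenvectors for $A$, with $\pi^*D'=(x_1\cdots x_{e-1}=0)$.

The variety $Z$ is smooth at the generic point of $C$, so $A$ acts faithfully on $\tilde C$, that is, on $x_e$. On the other hand $K_Z+D'$ is Cartier, so $A$ fixes
\[
\dlog x_1\wedge\dots\wedge\dlog x_{e-1}\wedge dx_e.
\]
Hence $A$ is trivial, and 3.3.3 follows.
\end{proof}

By 3.3.1, intersecting with $Y^0$ identifies the strata of $Z_s$ with the strata of $Y_s$ not contained in $N$. It preserves labels and inclusions. So the complex of strata of $Z_s$ is $\Sigma^0_s$. In particular $\Sigma^0_s$ is never empty.

\itm{3.4}
We now choose $\nu$. Cover $\cS_{\overline\Q}$ by finitely many charts as in 3.3, and define the charts and their models over a number field. From now on $S$ is the disjoint union of the charts, so $S\to\cS$ is \'etale and surjective. Fix $m\ge1$ such that $mE$ is Cartier for every component $E$ of $g^*\Delta$. Fix also a finite, surjective, generically \'etale morphism $S_1\to\cS$ from a scheme [LMB, 16.6].

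For a sufficiently divisible $\nu$, all these objects, and the relations between them, extend over $\Z[1/\nu]$. We keep their names. We may assume that:

3.4.1 $\cS$ is smooth and proper over $\Z[1/\nu]$, $f$ is semistable, and the formula of 3.2 holds.

3.4.2 A dense open subset $B^\circ\subset B[1/\nu]$ is open in $\cS\setminus\Delta$. Over it, $f$ is the given family and $S_1\to\cS$ is \'etale.

3.4.3 The $mE$ are effective Cartier divisors on $Z$, those over $\Delta_i$ add up to $mg^*\Delta_i$, and $K_{Z/S}\sim g^*L$ on the semistable locus.

3.4.4 Properties 3.3.1--3.3.3 hold at every geometric point of $S$.

For the last condition, note that the set of points where it fails is constructible and misses $S_\Q$. It therefore lies over finitely many primes.

\itm{3.5 Lemma.}
\emph{Let $|\nu|=1$ in $K$, let $b\in B^\circ(K)$, and put $X=\cX_b$. There are a finite Galois extension $K'/K$, with group $G$, and a split point $\gamma\in S(K'^\circ)$ lifting $b$. The induced map to $\cS$ factors through $[\Spec K'^\circ/G]$. The space $X^{\an}$ strongly deformation retracts onto $\Sigma_s/G$, and $\Sk(X)=\Sigma^0_s/G$.}

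\begin{proof}
After a finite separable extension, $b$ lifts to $S_1$. It then extends to the ring of integers, since $S_1$ is proper. That ring is henselian. So after a further unramified extension, the resulting point of $\cS$ lifts to $S$ and is split. Let $K'$ be a Galois closure.

For each element of $G$, the map $\Spec K'^\circ\to\cS$ and its conjugate agree at the generic point. The diagonal of $\cS$ is finite and $K'^\circ$ is normal, so this identification extends uniquely over $K'^\circ$. This gives the factorization, and hence an action of $G$ on $Y_\gamma$ that preserves the pull-back of each component of $D\subset\cY$.

Thus $G$ permutes the cells of $\Sigma_s$, and preserves labels and coordinates. The deformation of 2.4 is $G$-equivariant, and $X^{\an}=X_{K'}^{\an}/G$. The last assertion follows from 2.6.
\end{proof}

\sect{4 Proof of the retraction theorem.}
We keep the notation of 3.5. The pair $(\Sigma_s/G,\Sigma^0_s/G)$ does not involve the numbers $w_i$. It depends only on the labelled complex $\Sigma_s$ and on the permutations by which $G$ acts. We have to find the same data over a discretely valued field.

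\itm{4.1 Lemma.}
\emph{There are a discretely valued field $K_0$ of residue characteristic zero, and a point $b_0\in B^\circ(K_0)$, for which 3.5 produces a pair homeomorphic to $(\Sigma_s/G,\Sigma^0_s/G)$.}

\begin{proof}
If $s\notin\Delta$, both spaces are points, and a constant family will do. Otherwise let $T\subset\cS$ be as in 2.2. Let $\Gamma$ be the monodromy group of the local system of complexes on $T$, and $\tilde T\to T$ the corresponding connected Galois cover. The closed point of $[\Spec K'^\circ/G]$ maps to $T$. So $G$ acts on $\Sigma_s$ through a subgroup $H\subset\Gamma$.

Both $T$ and $\tilde T$ are connected and smooth over $\Z[1/\nu]$. Hence $T_\Q$ and $\tilde T_\Q$ are nonempty and irreducible. Blow up $T_\Q$, in an open substack of $\cS_\Q$ where it is closed. The exceptional divisor $F$ is a projective bundle over $T_\Q$. The pull-back of $\tilde T$ to $F$ is therefore irreducible, and so it is connected over the residual gerbe at the generic point of $F$.

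The divisor $F$ defines a divisorial valuation of the function field of $B$. Let $K_1$ be the completion. The completion of the blown up stack at the generic point of $F$ has the form $[\Spec K_1'^\circ/G_1]$, where $K_1'/K_1$ is a finite Galois extension with group $G_1$. Its reduced closed substack is the residual gerbe just mentioned. Enlarge $K'_1$ by an unramified extension, keeping it Galois over $K_1$, so that this point lifts to $S$ and is split. The restriction of $\tilde T$ to the gerbe is then given by a homomorphism $G_1\to\Gamma$. This is surjective, because the restriction is connected.

Let $K_0\subset K'_1$ be the fixed field of the preimage of $H$, and let $b_0$ be the generic point of $B$, viewed as a $K_0$-point. By 2.2, the pair attached to $b_0$ is $(\Sigma_s/H,\Sigma^0_s/H)$.
\end{proof}

Put $X_0=\cX_{b_0}$. We have $K_0\cong k((t))$ with $k$ of characteristic zero. Since the valuation is divisorial, $X_0$ comes from a family over a curve over $k$. By [NX, 3.3.6 and 4.2.4], $\Sk(X_0)$ is a strong deformation retract of $X_0^{\an}$.

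By 3.5 and 4.1, we have inclusions
\[
\Sk(X_0)=\Sigma^0_s/G\ \subset\ \Sigma_s/G\ \subset\ X_0^{\an}.
\]
The second inclusion and the composite are homotopy equivalences, and hence so is the first. It is the inclusion of a subcomplex of a finite CW complex. So $\Sigma_s/G$ strongly deformation retracts onto $\Sigma^0_s/G$.

We now apply 3.5 to $X$. The space $X^{\an}$ strongly deformation retracts onto $\Sigma_s/G$, and hence onto the compact polyhedron $\Sigma^0_s/G=\Sk(X)$. Also $\Sk(X)\cong\Sk(X_0)$. This proves 1.3, and all of 1.5 except the part that corresponds to 1.4.\qed

\itm{4.2 Remark.}
Suppose that $K$ is algebraically closed. Then $\Sk(X)=\Sigma^0_s$. By 2.6 this is also the essential skeleton of $X_0$ over any non-archimedean extension of $K_1'$. We may choose such an extension which is discretely valued, has algebraically closed residue field, and gives $X_0$ a semistable model. Results on the topology of skeleta in that setting therefore apply to $X$. For example, if $\cX$ is the family of smooth quintic 3-folds and $\dim\Sk(X)=3$, then $\Sk(X)$ is a 3-sphere, by [KX] and [NXY, \S 2].

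\sect{5 The torus fibration.}
Assume that $\dim\Sk(X)=n$, and replace $K$ by the field $K'$ of 3.5. Then $\gamma\in S(K^\circ)$ is split, $\Sk(X)=\Sigma^0_s$, and the pull-back $Z_\gamma$ is a projective model of $X$. In this section $\red$ refers to $Z_\gamma$, and we regard $Z_s$ and its strata as varieties over the residue field.

There are three steps. In A we define $\rho$. In B we find torus coordinates over a cell of dimension $n$ together with one adjacent wall. In C we show that these coordinates extend a little way across the wall.

\itm{A}
For a component $E$ of $g^*\Delta$ and a point $x\in X^{\an}$, put
\[
\alpha_E(x)=-\frac1m\log|h_E(x)|,
\]
where $h_E$ is a local equation of $mE$ at $\red(x)$. This is a continuous function $X^{\an}\to\R_{\ge0}$, and it is positive exactly when $\red(x)\in E$. By 3.4.3, the $\alpha_E$ with $E$ over $\Delta_i$ add up to $w_i$.

Let $J$ be the set of components through $\red(x)$, and $W(x)$ the stratum with label $J$ that contains $\red(x)$. Define $\rho(x)\in\sigma^\circ_{W(x)}\subset\Sigma^0_s$ to be the point with coordinates $\beta_E=\alpha_E(x)/w_i$, for $E\in J_i$.

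To check continuity, fix a stratum $W$. Let $U_W\subset Z_s$ be the complement of the strata that do not contain $W$. It is open, so $\red^{-1}(U_W)$ is closed. On this closed set, $\rho$ takes values in $\sigma_W$ and has the continuous coordinates $\alpha_E/w_i$. Finitely many such sets cover $X^{\an}$, so $\rho$ is continuous.

The points of $\Sigma^0_s$ reduce into $Y^0$, where the two models agree. So $\rho$ is a retraction, by 2.4. If $\Phi_t$ is a strong deformation retraction onto $\Sk(X)$, as in \S 4, then $\rho\circ\Phi_t$ joins $\rho$ to $\Phi_1$. Hence $\rho$ is homotopic to the identity relative to $\Sk(X)$.

\itm{B}
We use the following fact [Be2, 4.4]:

5.1 \emph{Suppose that an \'etale morphism of formal schemes over $K^\circ$ maps a subscheme of the special fiber isomorphically onto a subscheme of the special fiber of the target. Then it induces an isomorphism between their preimages under reduction.}

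\smallskip
Let $y$ be a stratum of dimension $0$, with label $J$. By 3.3.3, a neighborhood of $y$ in $Z_\gamma$ is \'etale over $\mathbb T_J$, and the rational point $y$ maps to the origin. By 5.1, $\rho^{-1}(\sigma_y^\circ)=\red^{-1}(y)$ is isomorphic to the subset of the torus where all $|x_E|<1$. Under this isomorphism $\rho$ becomes $\trop$. So $\rho$ is an affinoid torus fibration over the open cells of dimension $n$.

Now let $C$ be a stratum of dimension $1$, with label $J$. By 3.3.3, $C$ is a smooth proper curve. By adjunction and 3.4.3, the sum of $K_C$ and the $0$-dimensional strata on $C$ is trivial. There is at least one such stratum on $C$, by 3.3.2 and the assumption $\dim\Sk(X)=n$. Hence $C\cong\mathbb P^1$, and there are exactly two of them, $y_0$ and $y_\infty$. Write their labels as $J\cup\{E_0\}$ and $J\cup\{E_\infty\}$. Put
\[
P_0=\sigma^\circ_{y_0}\cup\sigma_C^\circ,\qquad P_\infty=\sigma^\circ_{y_\infty}\cup\sigma_C^\circ.
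\]
The union $P_0\cup P_\infty$ is an open neighborhood of the wall $\sigma_C^\circ$ in $\Sk(X)$.

\itm{5.2 Lemma.}
\emph{There is an affine neighborhood $U_0\subset Z_\gamma$ of $C\setminus\{y_\infty\}$, with equations $x_E$ on $U_0$ for the divisors $E\in J\cup\{E_0\}$, which define an \'etale morphism $U_0\to\mathbb T_{J\cup\{E_0\}}$. This morphism maps $C\setminus\{y_\infty\}$ isomorphically onto the $x_{E_0}$-axis of the special fiber.}

\begin{proof}
Choose a form of large degree whose restriction to $C$ vanishes only at $y_\infty$. The complement of its zero locus is an affine open set in which $C\setminus\{y_\infty\}\cong\mathbb A^1$ is closed. Shrink it around this line, so that it lies in the semistable locus and meets no components other than those in $J\cup\{E_0\}$.

Line bundles on $\mathbb A^1$ are trivial. Lifting generators and shrinking again, we obtain the equations $x_E$. For each $i$, the product of those over $\Delta_i$ is a unit times $t_i$. We absorb the unit into one $x_E$ with $E\in J_i$. This defines the morphism.

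The restriction of $x_{E_0}$ to $\mathbb A^1$ has a single simple zero, so it is an affine coordinate. This proves the last assertion. It also shows that, at every geometric point of the line, the map on completed local rings of the special fibers is surjective. The two rings are Noetherian, and they are abstractly isomorphic by semistability. So the map is bijective. Both schemes are flat and finitely presented over $K^\circ$, so the morphism is \'etale along the line. Shrinking once more gives $U_0$.
\end{proof}

Let $z_1,\dots,z_{n-1}$ be the $x_E$ with $E\in J$, omitting one from each $J_i$, and let $z_n=x_{E_0}$. These are coordinates on the torus of $\mathbb T_{J\cup\{E_0\}}$. They embed $P_0$ in $\R^n$ as a relatively open subset of the half space $u_n\ge0$, with the wall lying in $u_n=0$. By 5.1 and 5.2,
\[
z:\ \rho^{-1}(P_0)\longrightarrow\trop^{-1}(P_0)
\]
is an isomorphism, and it takes $\rho$ to $\trop$. In the same way we get an open set $U_\infty$, and coordinates $z'$ over $P_\infty$ with $z'_n=x_{E_\infty}$.

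\itm{C}
Fix $p\in\sigma_C^\circ$. The fiber $\rho^{-1}(p)$ is an affinoid torus, with two systems of coordinates $z$ and $z'$. A unit on an affinoid torus has a unique dominant monomial. So on this fiber
\[
z_j=c_j\,(z')^{m_j}(1+\varepsilon_j),\qquad c_j\in K^\times,\quad m_j\in\Z^n,\quad|\varepsilon_j|<1.
\]
Exchanging the roles of $z$ and $z'$ shows that the matrix $(m_j)$ is invertible over $\Z$. We replace $z'_j$ by $c_j(z')^{m_j}$, which changes the embedding of $P_\infty$ in $\R^n$ by an affine transformation.

The functions $x_{E_0}$ and $x_{E_\infty}$ restrict to affine coordinates on the two standard charts of $C$. So their product is a nonzero constant on $C\setminus\{y_0,y_\infty\}$. It follows that the new $z'_n$ is $c/x_{E_\infty}$ with $|c|=1$. Thus $z'$ embeds $P_\infty$ as a relatively open subset of the opposite half space $u_n\le0$.

All the $z_j$ and $z'_j$ are regular and invertible on the generic fiber of $U_0\cap U_\infty$. The analytification of this Zariski open set contains $\rho^{-1}(p)$. The inequalities
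\[
|z_j/z'_j-1|<1,\qquad j=1,\dots,n,\tag{5.3}
\]
hold on $\rho^{-1}(p)$, and they define an open subset of $X^{\an}$. The map $\rho$ is closed, because $X^{\an}$ is compact. So (5.3) holds on $\rho^{-1}(V)$ for some neighborhood $V\subset P_0\cup P_\infty$ of $p$.

In particular $|z_j|=|z'_j|$ over $V$, so the embeddings of $P_0$ and $P_\infty$ agree along the wall near $p$. Together they identify a neighborhood of $p$ with an open subset of $\R^n$, and then $\trop\circ z=\rho$. Choose a small closed cube $Q$ in this neighborhood, centered at $p$. Let $Q_0$ and $Q_\infty$ be its halves $u_n\ge0$ and $u_n\le0$. We claim that
\[
z:\ \rho^{-1}(Q)\longrightarrow\trop^{-1}(Q)
\]
is an isomorphism. The affinoid domains $\trop^{-1}(Q_0)$ and $\trop^{-1}(Q_\infty)$ form an admissible covering of the target, so it is enough to check this over each half. Over $Q_0$ it was proved in B.

Over $Q_\infty$, use $z'$ to identify the source with $\trop^{-1}(Q_\infty)$. Then $z$ becomes an endomorphism $\phi$ of this affinoid, with $\phi^*z'_j=z'_j(1+\varepsilon_j)$. By (5.3) and compactness, the supremum norms of the $\varepsilon_j$ are at most some $\delta<1$. For every $a\in\Z^n$ we then have
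\[
|\phi^*(z')^a-(z')^a|_{\sup}\le\delta\,|(z')^a|_{\sup}.
\]
The monomials form an orthogonal basis of the affinoid algebra for the supremum norm. So $\phi^*-\mathrm{id}$ has operator norm at most $\delta$, and $\phi^*$ is invertible. This proves the claim.

Restricting to the interior of $Q$, we see that $\rho$ is an affinoid torus fibration at $p$. With B, this covers all open cells of dimension $n$ and $n-1$. The proofs of 1.4 and 1.5 are complete.\qed

\end{document}
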